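\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Oo}{\mathcal O}
\newcommand{\bF}{\mathbf F}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bT}{\mathbf T}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fpb}{\overline{\mathfrak p}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\mR}{\mathcal R}
\newcommand{\mT}{\mathcal T}
\newcommand{\mM}{\mathcal M}
\newcommand{\mD}{\mathcal D}
\newcommand{\mA}{\mathcal A}
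\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[$R=T$ with Selmer groups of arbitrary rank]{An $R=T$ theorem for imaginary quadratic fields with Selmer groups of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an imaginary quadratic field and $p\geq5$ a split prime. At the non-anomalous Eisenstein maximal ideals considered by Berger and Klosin, we identify the ordinary pseudodeformation ring with the Hecke algebra of the integral homology of the Bianchi orbifold, torsion included. Earlier integral theorems in this setting require a Selmer group to be cyclic. Here the Selmer group and the $L$-value are unrestricted, and the isomorphism holds in every arithmetic weight and over the Iwasawa algebra.
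\end{abstract}
\maketitle

\section{Introduction}

The first $R=T$ theorems for residually reducible Galois representations are due to Skinner and Wiles \cite{SW97} and concern the field $\bQ$. Berger and Klosin \cite{BK09} found one over an imaginary quadratic field $F$. They assume that certain class groups vanish, so that the residual extension is unique, and that there is no reducible deformation modulo $\varpi^2$, which they deduce from an $L$-value being a uniformizer. Their deformation ring is then a discrete valuation ring. In \cite{BK11,BK13} they allow the $L$-value to be arbitrary, but the relevant Selmer group must still be cyclic. For non-cyclic Selmer groups they prove in \cite{BK15} a lifting theorem about a reduced torsion-free quotient of the deformation ring. It assumes that there are only finitely many deformations in characteristic zero, together with either a uniqueness property of modular extensions or a bound on the exponent of the Selmer group. In this paper we prove an integral $R=T$ theorem with none of these hypotheses.

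Here is the setting. We keep the standing assumptions of \cite{BK09}:
\begin{equation}\label{standing}
\begin{gathered}
F\neq\bQ(\sqrt{-1}),\bQ(\sqrt{-3}),\qquad p\geq5\text{ splits as }\fp\fpb,\qquad p\nmid\#\Cl_F,\\
q\not\equiv\pm1\pmod p\ \text{ for every prime }q\mid d_F.
\end{gathered}
\end{equation}
Let $\Oo$ be the ring of integers of a large $p$-adic field $E$, with uniformizer $\varpi$ and residue field $\bF$. Let $\phi$ be an unramified Hecke character of infinity type $z^2$. Put $\Psi=\phi_\fp\epsilon$, where $\epsilon$ is the cyclotomic character, and let $\chi$ be the reduction of $\Psi$. The Selmer group in question consists of the classes in $H^1(F,(E/\Oo)(\Psi^{-1}))$ that are unramified outside $p$ and trivial at $\fpb$. Let $X$ be its Pontryagin dual and $r=\dim_\bF X/\varpi X$.

If $r\geq2$ there is a whole projective space of residual extensions, and the ring to compare with a Hecke algebra is a pseudodeformation ring. Let $R$ be the universal ring for ordinary pseudodeformations of $1+\chi$ that have determinant $\Psi$ and are unramified outside $p$. It is an algebra over a two-variable Iwasawa algebra $\Lambda$, and we write $R_\kappa$ for its specialization at an arithmetic weight $\kappa$. Let $\bT_\kappa$ be the Hecke algebra of the ordinary part of $H^2_c(Y,V_\kappa)\cong H_1(Y,V_\kappa)$, localized at the Eisenstein maximal ideal. Here $Y$ is the Bianchi orbifold of tame level one and $V_\kappa$ is the integral coefficient system of weight $\kappa$. Let $\bT$ be the corresponding $\Lambda$-adic Hecke algebra. Precise definitions are in Section \ref{s2}.

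Our argument has three parts. We first choose Taylor--Wiles primes so that the matrices presenting two Selmer groups become generic. The patched deformation ring is then a quotient of an explicit determinantal ring $\mR$. Secondly we attach Galois pseudocharacters to torsion classes with no nilpotent ambiguity, so that the patched homology $M$ is an $\mR$-module. Since $\mR$ is singular and not equidimensional, the usual commutative algebra does not show that $M$ is free, and faithfulness of $M$ need not survive specialization. The third part resolves this. Integration over a modular curve inside $Y$, combined with Berger's bound for the denominator of the Eisenstein class, produces an embedding of the Eisenstein ideal of $\mR$ into $M$ that stays injective in every arithmetic weight.

\begin{thm}\label{intro}
Assume \eqref{standing}, and assume that $\phi(\varpi_{\fpb})\not\equiv1\pmod\varpi$. Then
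$$R\cong\bT,\qquad\text{and}\qquad R_\kappa\cong\bT_\kappa\ \text{ for every arithmetic weight }\kappa.$$
In weight two the Eisenstein ideal $J_2\subset\bT_2$ satisfies $J_2/J_2^2\cong X\otimes_\Oo X$, so it needs exactly $r^2$ generators.
\end{thm}

The condition on $\phi(\varpi_{\fpb})$ says that $p$ is not anomalous. It follows from the uniqueness statement on which \cite{BK09} rests, so the theorem contains the modularity theorem of that paper (Remark \ref{compare}). It also gives the modularity of deformations over Artinian rings, and it makes the numerical example of \cite{BK09} unconditional (Example \ref{ex}).

Several ingredients come from elsewhere. We patch complexes as Calegari and Geraghty do \cite{CG}. Dotto and Thorne \cite{DT} use large sets of Taylor--Wiles primes to prove the modularity of residually reducible $p$-adic representations over totally real fields. Our treatment of pseudodeformations follows Bella\"iche--Chenevier \cite{BC} and Wake--Wang-Erickson \cite{WWE}, and Wang-Erickson \cite{WE} describes their relations by cup and Massey products. The degree shifting on $U(2,2)$ is that of \cite{ACC}, and the twisting argument is a variant of Scholze's \cite{Sch}. For local-global compatibility without residual hypotheses see also \cite{AHTW}. The use of rational boundary cycles goes back to Serre \cite{Ser} and Berger \cite{B09}.

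We expect the homology to be free of rank one over $R_\kappa$, but we do not prove this. Our method does not exclude additional torsion supported on the Eisenstein locus; it shows that such torsion cannot change the Hecke algebra. We also do not treat anomalous primes or non-minimal level. That $\chi$ is anticyclotomic is essential for the use of the modular curve.

\section{Notation and terminology}\label{s2}

\subsection{Galois groups}
We assume \eqref{standing} throughout and enlarge $E$ whenever convenient. We write $D_v\supset I_v$ for decomposition and inertia groups, $\Frob_v$ for arithmetic Frobenius, $c$ for complex conjugation and $\omega$ for $\epsilon$ modulo $p$. The Hodge--Tate weight of $\epsilon$ is $1$. Results of \cite{BK09} are numbered as in its arXiv version.

For a finite set $Q$ of primes not dividing $p$, let $G_Q$ be the Galois group of the maximal extension of $F$ unramified outside $Q\cup\{\fp,\fpb\}$. Let $\Gamma_Q$ be its maximal abelian pro-$p$ quotient. Put $S_Q=\Oo[[\Gamma_Q]]$ and $\Lambda=S_\emptyset$, and let $\gamma:G_Q\to S_Q^\times$ be the tautological character. By \eqref{standing} and class field theory, $\Gamma_Q$ is the direct product of its inertia subgroups. Thus $S_Q=\Lambda[\Delta_Q]$, where $\Delta_Q=\prod_{v\in Q}\Delta_v$ and $\Delta_v$ is the $p$-part of $(\Oo_F/v)^\times$.

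If $Q$ is stable under $c$, then $g\mapsto cg^{-1}c$ induces an involution $\iota$ of $S_Q$. We let $S_Q^+$ be the quotient of $S_Q$ by the augmentation ideal of $\Lambda$ and all elements $x-\iota x$. In $S_Q^+$ the character $\gamma$ is anticyclotomic and unramified at $p$.

\subsection{Hecke characters}
The character $\Psi=\phi_\fp\epsilon$ is unramified outside $p$ and satisfies $\Psi^c=\Psi^{-1}$. Its restrictions to $I_\fp$ and $I_{\fpb}$ are $\epsilon^{-1}$ and $\epsilon$. Looking at these two inertia groups, one sees that $\chi$ is non-trivial on $G_{F(\mu_{p^\infty})}$ and that
\begin{equation}\label{distinct}
\chi^{-1},\quad\chi\omega,\quad\chi,\quad\chi^{-1}\omega\quad\text{are distinct and non-trivial.}
\end{equation}
From now on we assume $\phi(\varpi_{\fpb})\not\equiv1\pmod\varpi$. This is equivalent to each of the conditions
\begin{equation}\label{NA}
\chi|_{D_{\fpb}}\neq\omega,\qquad\chi|_{D_\fp}\neq\omega^{-1}.
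\end{equation}
A \emph{Taylor--Wiles set} is a finite $c$-stable set $Q$ of primes $v$, split over $\bQ$, with $Nv\equiv1\pmod p$ and $\chi(\Frob_v)\neq1$. Below $Q$ always denotes such a set.

\subsection{Pseudodeformations}
Let $A$ be a complete local Noetherian $\Oo$-algebra with residue field $\bF$. A \emph{pseudodeformation} over $A$ is a continuous two-dimensional $A$-valued pseudocharacter $t$ that lifts $1+\chi$ and has determinant $\Psi$. We extend $t$ linearly to the group algebra. Its kernel $\ker t$ is the two-sided ideal of all $x$ such that $t(gx)=0$ for every $g$.

\begin{definition}\label{ord}
A pseudodeformation is \emph{ordinary} if for $v\mid p$ there are characters $\theta_v:D_v\to A^\times$, with $\theta_\fp$ lifting $1$ and $\theta_{\fpb}$ lifting $\chi$, such that for $\theta'_v=\Psi\theta_v^{-1}$ we have
$$t|_{D_v}=\theta_v+\theta_v',\qquad(h-\theta_v(h))(h'-\theta'_v(h'))\in\ker t\quad(h,h'\in D_v).$$
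\end{definition}

The characters $\theta_v$ are unique. The conditions hold for the trace of a representation that has a $D_v$-stable line with character $\theta_v$. Let $R_Q$ be the universal ring for ordinary pseudodeformations of $G_Q$, and $R=R_\emptyset$. For $v\in Q$ the usual Taylor--Wiles argument shows that $D_v$ acts diagonally in $R_Q[G_Q]/\ker t$. Hence $t|_{D_v}=\theta_v+\theta'_v$ with $\theta_v$ lifting $1$. The restrictions to inertia of $\theta_\fp$, $\theta'_{\fpb}$ and $\theta_v$ $(v\in Q)$ make $R_Q$ an $S_Q$-algebra, and $R_Q\otimes_{S_Q}\Lambda=R$. The \emph{Eisenstein} pseudodeformation $\gamma+\Psi\gamma^{-1}$ defines a retraction $R_Q\to S_Q$.

A homomorphism $\kappa:\Lambda\to\Oo$ is an \emph{arithmetic weight of type $(a,b)$}, with $a,b\in\bZ_{\geq0}$, if it specializes $\theta_\fp|_{I_\fp}$ and $\theta_{\fpb}|_{I_{\fpb}}$ to $\epsilon^a$ and $\epsilon^{b+1}$ up to characters of finite order. We put $R_\kappa=R\otimes_{\Lambda,\kappa}\Oo$. The augmentation is called \emph{weight two} and is indicated by the subscript $2$.

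\begin{lemma}\label{tame}
Let $v\nmid p$, and suppose that $Nv$ differs in $\bF$ from $1$ and from $\chi(\Frob_v)^{\pm1}$. Then every pseudodeformation of $G_F$ is unramified at $v$. This applies to all $v\mid d_F$.
\end{lemma}

\begin{proof}
We may assume that $A$ is Artinian. The quotient of $A[G_F]/\ker t$ by its radical $\mathfrak r$ is $\bF\times\bF$. The image of $I_v$ lies in the $p$-group $1+\mathfrak r$, so it is generated by a tame element $\tau$. If $\tau-1\in\mathfrak r^j$, conjugation by $\Frob_v$ multiplies its class in $\mathfrak r^j/\mathfrak r^{j+1}$ by $Nv$. The eigenvalues of this conjugation are among $1$ and $\chi(\Frob_v)^{\pm1}$, so the class is zero. Hence $\tau=1$. If $v\mid d_F$, then $\chi(\Frob_v)=\pm1$ because $\chi$ is anticyclotomic.
\end{proof}

\subsection{Cohomology of the symmetric space}
For a compact open subgroup $K$ let $Y_K=\GL_2(F)\backslash(\mathbf H_3\times\GL_2(\mathbf A_{F,f})/K)$. This is an orbifold with stabilizers of order prime to $p$. We write $Y_0(\mathfrak n)$ for level $\Gamma_0(\mathfrak n)$, and $\partial Y_K$ for the Borel--Serre boundary.

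We normalize Hecke operators as in \cite[\S\S2.2, 5.2]{ACC}, but dualize the Galois representations used there. Thus $T_v$ acts on a cuspidal $\pi$ by $\tr\rho_\pi(\Frob_v)$. For $v\in Q\cup\{\fp,\fpb\}$, the operator $U_v$ and the diamond operators combine into a Hecke-valued character $\theta_v^{\rm aut}$ of the Weil group at $v$. For $v\mid p$ it is defined on ordinary parts and is the character expected on the $D_v$-stable line. Let $\fm$ be the maximal ideal with $T_v\equiv1+\chi(\Frob_v)$ for $v\nmid pd_F$, $v\notin Q$, with $\theta_v^{\rm aut}\equiv\theta_v$, and with central character congruent to $\phi_\fp$.

Let $A$ be a finite quotient of $S_Q$. For large $m$, the restrictions to inertia of the $\theta_v$ and $\theta'_v$ define a local system of rank one over $A$ on $Y_0(p^mQ)$. Take the ordinary $\fm$-part, with central character $\phi_\fp$, of its compactly supported, usual and boundary cohomology. In the limit over $A$ we obtain an exact triangle of perfect complexes of $S_Q$-modules
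$$C_{c,Q}\to C_Q\to C_{\partial,Q}\to$$
with Hecke action. Put $M_Q=H^2(C_{c,Q})$ and $M_\kappa=M_\emptyset\otimes_{\Lambda,\kappa}\Oo$. We let $\bT$ and $\bT_\kappa$ be the algebras generated over $\Lambda$ by the $T_v$, $v\nmid pd_F$, acting on $M_\emptyset$ and $M_\kappa$. The next proposition collects standard facts.

\begin{prop}\label{facts}
\begin{enumerate}
\item The triangle for $Q$, tensored over $S_Q$ with $\Lambda$, is the triangle for $\emptyset$. At an arithmetic weight $\kappa$ of type $(a,b)$ the latter computes the ordinary $\fm$-part of the cohomology of the classical coefficient system $V_\kappa$, which has weight $(2a+2,2b+2)$.
\item The complexes $C_{c,Q}$ and $C_Q$ have Tor-amplitude in $[1,2]$. There is a Hecke-equivariant isomorphism $C_Q\cong R\Hom(C_{c,Q},S_Q)[-3]$.
\item $C_{\partial,Q}$ is a free module $S_Q\partial_1\oplus S_Q\partial_2$ in degree one. Hecke operators act on it through the Eisenstein pseudodeformation.
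\item $M_\kappa\otimes\overline\bQ_p$ is a direct sum of eigenlines with distinct systems of $T_v$-eigenvalues. One of them is the image of the boundary cohomology and the others are cuspidal. The $\fm$-part of $H^1_c(Y,V_\kappa)\otimes E$ is cuspidal. If $a\neq b$ there are no cuspidal classes.
\item After tensoring over $\Lambda$ with the augmentation, the triangle is a direct summand of the corresponding one for $Y_0(Q)$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) consists of Hida's control theorem and the comparison of levels at Taylor--Wiles primes \cite[\S\S5--6]{KT}, \cite[\S5.2]{ACC}. The latter uses only that $Nv\equiv1$ and that the residual Frobenius eigenvalues are distinct. For (2), the groups $H^0$ and $H^3_c$ vanish at $\fm$ since $\chi\neq\omega^{\pm1}$. The isomorphism is Poincar\'e duality, composed with the Atkin--Lehner operator and the twist by the central character.

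The ordinary boundary cohomology has one piece for each pair $(w_\fp,w_{\fpb})$ of Weyl elements, placed in degree equal to its length \cite{Har,Hid}. On each piece $T_v$ acts as the sum of two global characters, and $w_v$ determines which of them restricts to $\theta_v^{\rm aut}$. Our choice of $\fm$ forces $w_\fp\neq w_{\fpb}$, and it selects one Bruhat cell at each $v\in Q$. Each of the two remaining pieces is a copy of $\Oo[[\Gamma_Q]]$. This gives (3). Part (4) follows from the Eichler--Shimura--Harder isomorphism \cite{Har}, strong multiplicity one, and the fact that the image of $H^1(Y)$ in $H^1(\partial Y)$ is Lagrangian. Finally, $p$-stabilization at $v\mid p$ is an isomorphism on ordinary parts in weight two once $U_v^2$ is not congruent to the central character. This is condition \eqref{NA}, and (5) follows.
\end{proof}

We also write $\partial_i$ for the image of $\partial_i$ in $M_Q$.

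\section{Selmer groups and auxiliary primes}\label{s3}

In this section we present the two Selmer groups that govern reducible deformations by square matrices, and we show that $Q$ can be chosen to make these matrices generic. Put $\Theta=\gamma^2\Psi^{-1}$. For a finite $S_Q$-module $W$ define
\begin{align*}
\Sel_Q(W)&=\ker\big(H^1(G_Q,W(\Theta))\to H^1(D_{\fpb},W(\Theta))\big),\\
\Sel'_Q(W)&=\ker\big(H^1(G_Q,W(\Theta^{-1}))\to H^1(D_\fp,W(\Theta^{-1}))\big).
\end{align*}
For $v\in Q$ the characters \eqref{distinct} have no $D_v$-cohomology. Hence $\Sel_Q(\bF)$ does not depend on $Q$, and its dimension is $r$.

\begin{lemma}\label{matrix}
There is an $r\times r$ matrix $L_Q$ over the maximal ideal of $S_Q$ such that, functorially in $W$, the groups $\Sel_Q(W)$ and $\Sel'_Q(W)$ are the kernels of $L_Q$ and $\iota L_Q$ on $W^r$.
\end{lemma}

\begin{proof}
The fibre of $R\Gamma(G_Q,S_Q(\Theta))\to R\Gamma(D_{\fpb},S_Q(\Theta))$ is a perfect complex whose formation commutes with change of coefficients \cite{Nek}. With coefficients in $W$ its $H^1$ is $\Sel_Q(W)$, because $\chi|_{D_{\fpb}}\neq1$. With coefficients in $\bF$ its cohomology lies in degrees $1$ and $2$, by \eqref{distinct} and global duality. Its Euler characteristic is zero, since the global and the local one both equal $-1$. So its minimal model is $S_Q^r\to S_Q^r$, and we let $L_Q$ be the differential. As $\iota\Theta=(\Theta^{-1})^c$, conjugation by $c$ shows that $\iota L_Q$ is the differential of the analogous complex for $\Sel'_Q$.
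\end{proof}

Let $B_Q$ be the $S_Q$-module with generators $b=(b_1,\dots,b_r)$ and relations $L_Qb=0$, so that $\Hom(B_Q,W)=\Sel_Q(W)$. Define $B'_Q$, with generators $b'$, in the same way from $\iota L_Q$. In weight two both $B_\emptyset$ and $B'_\emptyset$ specialize to $X$.

\begin{thm}\label{generic}
For every $N\geq1$ there is a Taylor--Wiles set $Q$ of $4r^2$ primes, all with $Nv\equiv1\pmod{p^N}$, such that the $2r^2$ entries of $L_Q$ and $\iota L_Q$ are linearly independent in $\fm_{S_Q}/(\fm_{S_Q}^2,\fm_\Lambda)=\Delta_Q\otimes\bF$.
\end{thm}

\begin{proof}
We first compute the linear terms for an arbitrary $Q$. By \eqref{NA} we have $H^0(D_\fp,\chi\omega)=0$. So the $H^2$ of the residual complex in Lemma \ref{matrix} is dual to the space of classes in $H^1(G_\emptyset,\chi\omega)$ that are trivial at $\fp$. Choose cocycles $y_1,\dots,y_r$ giving a basis of this space, and cocycles $x_1,\dots,x_r$ giving a basis of $\Sel_\emptyset(\bF)$. The assertion is invariant under change of bases, so we may use these.

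The derivative of the differential along $\lambda\in\Hom(\Gamma_Q,\bF)$ is the Bockstein map $x\mapsto2\lambda\cup x$. Hence the linear term of the $(i,j)$ entry of $L_Q$ is, up to the factor $\pm2$, the product of Selmer classes
$$x_j\cup y_i\in H^2_c(G_Q,\omega)=\Gamma_Q\otimes\bF.$$
The ordinary cup product is locally trivial at $\fp$ and $\fpb$. Since $p\nmid\#\Cl_F$, it is the coboundary of a continuous $1$-cochain $z_{ij}$ on $G_\emptyset$. At each $v\in Q\cup\{\fp,\fpb\}$, subtract from $z_{ij}$ the primitive given by the local trivialization of $x_j$ or $y_i$. This gives a class in $H^1(D_v,\omega)=F_v^\times\otimes\bF$, and the product above is the image of these classes under the reciprocity map. We adjust $z_{ij}$, independently of $Q$, by a Kummer cocycle from $\Oo_F[1/p]^\times\otimes\bF$ so that the classes at $\fp$ and $\fpb$ are units. They then contribute nothing to $\Delta_Q\otimes\bF$.

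Suppose that all $x_j$ and $y_i$ vanish at a chosen Frobenius element $\Frob_v$, where $v\in Q$. Then the class at $v$ is the unramified homomorphism $z_{ij}|_{D_v}$. So the $\Delta_v$-component of the linear term of $L_Q$ is a non-zero multiple of the matrix $z(\Frob_v)=(z_{ij}(\Frob_v))$. The same construction for $\Sel'$ gives cocycles $x'_j$, $y'_i$ with values in $\chi$, $\chi^{-1}\omega$, and a matrix of cochains $z'$ that computes the linear term of $\iota L_Q$.

Let $K=F(\chi,\mu_p)$, which has degree prime to $p$ over $F$. By \eqref{distinct}, the restrictions of the $4r$ cocycles to $G_K$ are linearly independent homomorphisms. Thus the values of $(x,y,x',y')$ on $G_K$ span $\bF^{4r}$. For $g,h\in G_K$ all the cocycles vanish at the commutator $[g,h]$, while
$$z_{ij}([g,h])=\pm\big(x_j(g)y_i(h)-x_j(h)y_i(g)\big),$$
and similarly for $z'$. By bilinearity the values of $(z,z')$ on these commutators span $\bF^{2r^2}$.

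Fix $\sigma\in G_{F(\mu_{p^\infty})}$ with $\chi(\sigma)\neq1$. We may assume that the $4r$ cocycles were chosen to vanish at $\sigma$. On the closed subgroup generated by $\sigma$ and the commutators, they all vanish and $(z,z')$ is a homomorphism. We can therefore find $2r^2$ elements of the form $\sigma[g,h]$ at which the values of $(z,z')$ form a basis of $\bF^{2r^2}$. By the Chebotarev density theorem there are split primes, of distinct residue characteristics, with Frobenius elements so close to these that $\chi$, $\epsilon\bmod p^N$ and all our cochains take the same values. These primes and their conjugates form the required set.
\end{proof}

\section{Cohomology classes and Galois representations}\label{s4}

This section contains the two automorphic inputs: a linear form on $M_Q$, and an action of $R_Q$ on a large quotient of $M_Q$.

\subsection{Eisenstein congruences}
Let $\ell_2\in\Oo$ be the weight two specialization of $\det L_\emptyset$. Let $L^{\rm int}(0,\phi)\neq0$ be the normalized $L$-value of \cite[\S2.2]{BK09}. We use two known results.

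First, the main conjecture \cite{Rub}, applied as in \cite[p.~532]{Wil}, gives
\begin{equation}\label{MC}
\#X\leq\#\big(\Oo/L^{\rm int}(0,\phi)\big);
\end{equation}
see \cite[Lemma 5.15]{BK09}. Secondly, Berger shows that one can write $\phi=\phi_1/\phi_2$ so that Harder's Eisenstein class for $(\phi_1,\phi_2)$ has integral restriction to the boundary and has denominator divisible by $L^{\rm int}(0,\phi)$. See \cite{B08,B09}; this is the input for \cite[Theorem 14]{B09} and \cite[Theorem 4.2]{BK09}.

\begin{thm}[Berger, Rubin, Wiles]\label{denom}
We have $\ell_2\neq0$. If $f:M_2\to\Oo$ is a linear form on which each $T_v$ acts by $1+\Psi(\Frob_v)$, then $\ell_2$ divides $f(\partial_1)$ and $f(\partial_2)$.
\end{thm}

\begin{proof}
The Fitting ideal of $X$ is $(\ell_2)$, so $\ell_2$ divides $L^{\rm int}(0,\phi)$ by \eqref{MC}. By Proposition \ref{facts}(2) and (5), $f$ is an integral Eisenstein class in $H^1$ of level one. Twisting by $\phi_2\circ\det$ makes the coefficients constant and turns $f$ into an integral class proportional to Berger's. Its restriction to the boundary is therefore divisible by $L^{\rm int}(0,\phi)$.
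\end{proof}

\begin{prop}\label{curve}
There is an $S_Q$-linear map $e_Q:M_Q\to S_Q^+$ such that $e_Q(\partial_1)$ and $e_Q(\partial_2)$ are units.
\end{prop}

\begin{proof}
By Proposition \ref{facts}(5), $M_Q\otimes S_Q^+$ is a direct summand of $H^2_c(Y_0(Q),\mathcal L)$ for a local system $\mathcal L$ of rank one over $S_Q^+$. Let $n_Q$ be the product of the rational primes below $Q$. An element of $\Gamma_0(n_Q)\subset\mathrm{SL}_2(\bZ)$ with diagonal entries $a,d$ acts on $\mathcal L$ by $\prod_{v\in Q}\gamma_v(a/d)^{\pm1}$, where $\gamma_v$ is the local component of $\gamma$. The factors at $v$ and $v^c$ cancel because $\gamma$ is anticyclotomic in $S_Q^+$. So $\mathcal L$ becomes constant under the proper map $\Gamma_0(n_Q)\backslash\mathbf H_2\to Y_0(Q)$. We define $e_Q$ by integration over this modular curve.

By Stokes' theorem $e_Q(\partial_i)$ is, up to sign, the integral of $\partial_i$ over the boundary circles of the modular curve. We compute it modulo the maximal ideal. At level one, the restriction of $\partial_i$ to the torus $\Oo_F\backslash\mathbf C$ at the cusp $\infty$ is a non-zero multiple of one of the two ring homomorphisms $\Oo_F\to\bF$. It is therefore non-zero on every rational integer prime to $p$.

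At level $Q$, the class $\partial_i$ is the $U_v$-stabilization of this class at all $v\in Q$. Since $Nv\equiv1\pmod p$, the two $U_v$-eigenvectors of an unramified principal series over $\bF$ are the two Iwahori-fixed functions supported on a single cell. We chose the eigenvalue belonging to the same global character at every $v$, so the cell is the same for every $v$. Hence exactly one cusp of $\Gamma_0(n_Q)$ contributes, either $\infty$ or $0$. Its width is prime to $p$, so its contribution is non-zero.
\end{proof}

\subsection{Residually reducible Galois pseudocharacters}

\begin{thm}\label{LGC}
The classes $\partial_1,\partial_2$ can be numbered, independently of $Q$, so that the action of $S_Q$ on $M_Q/S_Q\partial_1$ extends to an action of $R_Q$ in which $t(\Frob_v)$ acts as $T_v$ and $\theta_v$ acts as $\theta_v^{\rm aut}$.
\end{thm}

\begin{proof}
Let $V$ be the algebraic coefficient system of type $(a,b)=(6,1)$. By the control theorem, $M_Q/S_Q\partial_1$ is the inverse limit of its quotients $\mM$ coming from the cohomology of $V$ at level $\Gamma_1(p^m)$. Fix $m$ and let $\mT$ be the algebra generated by all our Hecke operators on $\mM$. It suffices to construct the appropriate pseudodeformation over $\mT$. In this proof we write $\theta_v$ for $\theta_v^{\rm aut}$. Let $\Sigma$ consist of $Q$ and the primes dividing $pd_F$, and let $G$ be the Galois group with ramification restricted to $\Sigma$.

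Call a character $\eta$ of $G_F$ \emph{admissible} if it comes from a Dirichlet character with the following properties. Its conductor is a prime $u$ not below $\Sigma$. Its order is an odd prime $n\nmid p\,\#\bF^\times$. It is non-trivial at $p$ and at the primes below $Q$. For any such $n$ the Chebotarev density theorem gives infinitely many admissible $\eta$, and we may ask that they be non-trivial at finitely many further primes. Put $\mT_\eta=\mT\otimes_\Oo\Oo[\mu_n]$.

\begin{lemma}\label{four}
For each admissible $\eta$ there is a continuous four-dimensional pseudocharacter $t_\eta:G_F\to\mT_\eta$, unramified outside $\Sigma$ and $u$, with the following properties.
\begin{enumerate}
\item For $v\notin\Sigma$, $v\nmid u$, and $j=1,2$,
$$t_\eta(\Frob_v^j)=\eta(\Frob_v)^j\tau_{v,j}+\eta(\Frob_v)^{-j}\tau'_{v,j}.$$
Here $\tau_{v,1}=T_v$, $\tau_{v,2}=T_v^2-2\Psi(\Frob_v)$, and $\tau'_{v,j}\in\mT$ is independent of $\eta$.
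\item For $v\in Q\cup\{\fp,\fpb\}$ we have $t_\eta|_{D_v}=\eta\theta_v+\eta\theta'_v+\eta^{-1}\alpha_v+\eta^{-1}\alpha'_v$, where $\alpha_v,\alpha'_v$ are $\mT$-valued characters independent of $\eta$.
\item For $v\mid p$ these four characters can be listed as $\nu_1,\dots,\nu_4$, with $\eta\theta_v$ before $\eta\theta'_v$, so that $\prod_{i=1}^4(h_i-\nu_i(h_i))\in\ker t_\eta$ for all $h_i\in D_v$.
\end{enumerate}
\end{lemma}

We postpone the proof of the lemma. On the open set $\{\eta\neq1\}$ of $G_F$ consider the continuous function
$$f_\eta=\frac{\eta\,t_\eta-\eta^{-1}t_{\eta^{-1}}}{\eta^2-\eta^{-2}}.$$
It takes the value $T_v$ at $\Frob_v$. So if $\eta'$ is admissible with a different conductor, $f_\eta$ and $f_{\eta'}$ agree where both are defined. Each of them is invariant under the closed normal subgroup generated by inertia at the conductor of the other, and that subgroup can be used to move any element into the domain of the other. It follows that they descend to one continuous function $t$ on $G$, independent of $\eta$. It satisfies $t(\Frob_v)=T_v$ for all $v\notin\Sigma$, so it takes values in $\mT$. In the same way the $\tau'_{v,1}$ define a function $t'$ on $G$. By density $t_\eta=\eta t+\eta^{-1}t'$, so $t_\eta$ factors through $G\times\mu_n$.

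Let $\varepsilon\in\mT_\eta[\mu_n]$ be the central idempotent of the group algebra attached to the tautological character of $\mu_n$. Then $t(g)=t_\eta(\varepsilon g)$ for $g\in G$. Hence $t$ is a pseudocharacter \cite[\S1.2]{BC}. It lifts $1+\chi$, so it has dimension two. Its determinant is $\Psi$ by (1) with $j=2$.

Let $v\in Q\cup\{\fp,\fpb\}$. By (2) we have $t(h)=\theta_v(h)+\theta'_v(h)$ whenever $h\in D_v$ and $\eta(h)\neq1$ for some admissible $\eta$. Such $h$ are dense, so the identity holds on $D_v$.

Now let $v\mid p$, and choose $g_0\in D_v$ with $\chi(g_0)\neq1$ and $\eta(g_0)\neq1$. In (3) put an arbitrary $h$ in the factor belonging to $\eta\theta_v$, put $g_0$ in the other three, and multiply by $\varepsilon$. We get a relation in $\mT_\eta[G]/\ker t$. The factors belonging to $\alpha_v$ and $\alpha_v'$ become unit multiples of $g_0-a$, where the residue class of $a$ is not in $\bF$. They are invertible by the Cayley--Hamilton identity and commute with $g_0$, so they can be cancelled. We are left with
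$$(h-\theta_v(h))(g_0-\theta'_v(g_0))=0.$$
The second factor is a unit multiple of the idempotent $e_1$ on which $g_0$ acts by $\theta_v(g_0)$. So $D_v$ is upper triangular with respect to $e_1$ and $1-e_1$, with diagonal characters $\theta_v,\theta'_v$. Thus $t$ is ordinary. It is unramified at the primes dividing $d_F$ by Lemma \ref{tame}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{four}]
We extend coefficients to $\Oo[\mu_n]$. Let $\widetilde G$ be the quasi-split group $U(2,2)$ attached to $F/\bQ$, with Siegel, Klingen and Borel subgroups $P$, $P'$ and $B$. The Levi factor of $P$ is $\mathrm{Res}_{F/\bQ}\GL_2$. We choose the level to be unipotent upper triangular modulo $p^m$ at $p$, the pro-$q$ Iwahori subgroup at each $q$ below $Q$, the principal congruence subgroup at $u$, and the group of integral points elsewhere. Let $\widetilde X$ be the associated locally symmetric space, which has real dimension $8$. Let $K$ be the induced level on the Levi factor.

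The Satake transform to the Levi factor corresponds to $\rho\mapsto\rho\oplus\rho^{c,\vee}\epsilon^3$ \cite[\S2.2]{ACC}. For the type $(6,1)$ the two summands have Hodge--Tate weights $\{6,-7\}$ and $\{4,1\}$ at $\fp$. Let $\widetilde V$ be the coefficient system on $\widetilde X$ that corresponds to
$$(k_1,k_2,k_3,k_4)=(6,4,1,-7).$$
Its highest weight is regular. The weight of $V$ arises from it through the shuffle $w=(k_1,k_4\,|\,k_2,k_3)$, which has length two.

Let $\widetilde\bT$ be the algebra generated by the spherical Hecke operators away from $\Sigma$ and $u$, the centres of the Hecke algebras at the primes below $Q$, and the $U_p$ and diamond operators at $p$. The operators at $p$ define an ordered list of four characters. Twisting by $\eta\circ\det$, the Satake transform and the shuffle $w$ define a homomorphism $\widetilde\bT\to\mT_\eta$. It sends the universal Frobenius traces and local traces to the right hand sides of (1) and (2), and it sends the list at $\fp$ to $(\eta\theta_\fp,\eta^{-1}\alpha_\fp,\eta^{-1}\alpha'_\fp,\eta\theta'_\fp)$. Let $\widetilde\fm$ be the inverse image of the maximal ideal, and put $H=H^4(\widetilde X,\widetilde V)^{\rm ord}_{\widetilde\fm}$. We shall construct a pseudocharacter over the Hecke algebra of $H$, and then show that the twist of $\mM$ is a subquotient of $H$.

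\emph{Step 1: the middle degree.} Choose a split prime $q\equiv1\pmod p$, away from the level, at which $\chi$ and $\eta$ are non-trivial. The four Frobenius eigenvalues of $\widetilde\fm$ above $q$ are distinct, so $\widetilde\fm$ is decomposed generic. By the vanishing theorem of Caraiani--Scholze \cite{CS} and Koshikawa \cite{Kos}, $H$ is torsion-free and surjects onto $H^4(\partial\widetilde X,\widetilde V)^{\rm ord}_{\widetilde\fm}$. In this form the theorem has no condition on $[F:\bQ]$ or on the number of residual constituents; see \cite[Theorem 2.1.28]{CN}.

In regular weight, the cohomology in characteristic zero is a direct sum of representations induced from cuspidal cohomology of Levi subgroups \cite[Theorem 19]{Fra}, \cite{LS}. The Levi factor of $P$ does not contribute, because no partition of the $k_i$ into two pairs gives equal differences. The other Levi subgroups are $\widetilde G$, $\mathrm{Res}\,\GL_1\times U(1,1)$ and the torus. For these, class field theory and \cite[Theorem 2.3.3]{ACC} attach a four-dimensional Galois representation to each summand. It is de Rham with weights $k_i$ at $\fp$. It is compatible with the local Langlands correspondence, up to semisimplification, at all split primes, including $p$.

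Regularity implies that the ordinary part of the local factor at $p$ of a summand has dimension at most one. So $\widetilde\bT$ acts semisimply on $H\otimes\overline\bQ_p$. If that ordinary part is non-zero, weak admissibility shows that the Galois representation is upper triangular on $D_\fp$, with the four Hecke characters on the diagonal in their given order (see \cite[\S5.4]{ACC}). By conjugate self-duality the corresponding statement holds at $\fpb$. As $H$ is torsion-free, its Hecke algebra is reduced and flat over $\Oo$. By the Chebotarev density theorem it carries a pseudocharacter satisfying the universal forms of (1), (2) and (3).

\emph{Step 2: the Siegel stratum.} Let $X_P\subset\partial\widetilde X$ be the open Siegel stratum. Its frontier is the Borel stratum $X_B$, and its complement is the closure $\overline X_{P'}$ of the Klingen stratum. In the ordinary part of $R\Gamma_c(X_P,\widetilde V)$, take the direct summand indexed by the trivial double coset away from $p$. The Bruhat filtration at $p$ has one graded piece for each of the six shuffles $w'$. This piece is the ordinary part of $R\Gamma_c(Y_K,V_{w'})$, where $V_{w'}$ is the corresponding coefficient system, moved up in degree by the length of $w'$. On it the four characters are those of the two Levi blocks, shuffled by $w'$. This is the computation of \cite[\S5.3 and the proofs of Theorems 5.4.1, 5.4.3]{ACC}, where the non-Eisenstein hypothesis serves only to discard the other strata. It is local at $p$ and functorial in the complex being induced. It therefore applies also to $X_B$ and $\partial Y_K$, compatibly with the connecting maps $\delta$.

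Localize at $\widetilde\fm$, and also at the $\eta$-twist of the spherical and central part of $\fm$ for the Levi factor. On every graded piece the two characters of the first block must have product $\eta^2\chi$ residually. For $w'\neq w$ this product is an $\bF$-valued character times $1$ or $\eta^{-2}$. Since $\eta(\Frob_\fp)$ has order $n$, only $w$ survives. Thus $H^4_c(X_P,\widetilde V)$ and $H^3(X_B,\widetilde V)$ have as compatible direct summands the $\eta$-twists of
$$\mM'=H^2_c(Y_K,V)^{\rm ord}_\fm\qquad\text{and}\qquad H^1(\partial Y_K,V)^{\rm ord}_\fm=\mD_1\oplus\mD_2.$$
Here we omit from $\fm$ the operators at $Q$ and $u$. The summands $\mD_i$ are the two pieces described in the proof of Proposition \ref{facts}(3), and they are free over $\Oo$.

\emph{Step 3: the Klingen stratum.} The kernel of $H^4_c(X_P)\to H^4(\partial\widetilde X)$ is the image of
$$H^3(\overline X_{P'})\to H^3(X_B)\xrightarrow{\ \delta\ }H^4_c(X_P).$$
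We claim that $H^3(\overline X_{P'})$ has zero projection to one of the $\mD_i$. As these are torsion-free, we may invert $p$. By Kostant's theorem $H^3(X_B)$ is then a direct sum over the orderings of $k_1,\dots,k_4$ of length three. The summands are distinguished by the infinity types of the Hecke characters through which the torus acts. The two $\mD_i$ belong to the orderings obtained from $w$ by reversing one block, namely
$$(k_1,k_4\,|\,k_3,k_2)\qquad\text{and}\qquad(k_4,k_1\,|\,k_2,k_3).$$
Again by Kostant's theorem, the cohomology of $\overline X_{P'}$ comes from that of the curves attached to $U(1,1)$, with non-trivial irreducible coefficients. These curves have only $H^1$. So the restriction to $X_B$ lies in the summands whose two middle entries are in increasing order. Exactly one of our two orderings has this property, whichever block is listed first. We call the corresponding summand $\mD_1$. This proves the claim and fixes the numbering.

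The kernel of $\mM'\to H^4(\partial\widetilde X)$ is therefore contained in $\delta\mD_1$. By Step 1, $\mM'/\delta\mD_1$ is a subquotient of $H$. Finally, $H^3_c$ vanishes at $\fm$, so trace maps are surjective on $H^2_c$, and $\mM$ is a quotient of $\mM'/\delta\mD_1$. Hence $\widetilde\bT\to\mT_\eta$ factors through the Hecke algebra of $H$.
\end{proof}

\section{Deformations of $1+\chi$}\label{s5}

\subsection{Generators and relations}
Give the variables $b_1,\dots,b_r$ degree $1$ and $b'_1,\dots,b'_r$ degree $-1$. The subscript $0$ denotes the part of degree zero.

\begin{prop}\label{present}
There are $r\times r$ matrices $L,L'$ over $S_Q[[b,b']]_0$, congruent to $L_Q,\iota L_Q$ modulo the products $b_ib'_j$, and a surjection of $S_Q$-algebras
$$\big(S_Q[[b,b']]/(Lb,L'b')\big)_0\twoheadrightarrow R_Q$$
that sends the $b_ib'_j$ into the kernel of the Eisenstein retraction.
\end{prop}

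\begin{proof}
Fix $g_0\in I_\fp$ with $\chi(g_0)\neq1$. Consider lifts $\rho$ of $\mathrm{diag}(1,\chi)$ on $G_Q$, with determinant $\Psi$, such that $\rho(g_0)$ is diagonal, $\rho|_{D_\fp}$ is upper triangular, and $D_{\fpb}$ preserves a line lifting the second axis. Let $\mA$ be their universal ring. Conjugation by the diagonal torus grades each $\mA/\fm_\mA^k$, with the upper right entries in degree $1$ and the lower left entries in degree $-1$.

The trace gives a map $R_Q\to\mA_0$. The ring $\mA_0$ is topologically generated by diagonal entries and by products of an upper and a lower entry. These can be expressed through traces by means of $g_0$, so the map is surjective. To see that it is injective, let $A$ be an Artinian quotient of $R_Q$. With the idempotents given by $g_0$, the algebra $A[G_Q]/\ker t$ is a generalized matrix algebra. It embeds into the $2\times2$ matrices over a graded commutative ring with degree zero part $A$ \cite[Proposition 1.3.13, Theorem 1.4.4]{BC}. Definition \ref{ord} says that the resulting representation satisfies our local conditions. So $R_Q\to A$ factors through $\mA_0$. Hence $R_Q=\mA_0$.

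Let $\mathfrak i\subset\mA$ be generated by the off-diagonal entries. Then $\mA/\mathfrak i=S_Q$. Upper triangular lifts over $S_Q\oplus W$ with the universal diagonal are classified by $\Sel_Q(W)$, and lower triangular ones by $\Sel'_Q(W)$. Therefore $\mathfrak i/\mathfrak i^2=B_Q\oplus B'_Q$. Homogeneous lifts of the generators give a surjection $S_Q[[b,b']]\to\mA$. Each entry of $L_Qb$ maps to an element of $\mathfrak i^2$ of degree one. Such an element is a combination of the $b_j$ with coefficients of degree zero in the ideal $(b_ib'_k)$. Subtracting these coefficients from $L_Q$ gives $L$, and $L'$ is obtained in the same way.
\end{proof}

\subsection{Patching}
For each $N$ choose $Q_N$ as in Theorem \ref{generic}. Put $S=\Lambda[[\bZ_p^{4r^2}]]$ and $d=\dim S$. Choose surjections $S\to S_{Q_N}$, using conjugate generators at conjugate primes. Then $\iota$ lifts to $S$, independently of $N$. Define $S^+=S/\ft$ as we defined $S_Q^+$. It is a power series ring over $\Oo$.

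Fix a non-principal ultrafilter on the set of indices $N$. The rings $R_{Q_N}$, the matrices of Proposition \ref{present}, minimal models of the complexes of Proposition \ref{facts}, and the forms $e_{Q_N}$ all have bounded size modulo each power of the maximal ideals. Take their limits along the ultrafilter modulo each such power, and then the inverse limit. We obtain:
\begin{itemize}
\item matrices $L,L'$ over $S[[b,b']]_0$, whose reductions $\overline L,\overline L{}'$ over $S$ satisfy $\overline L{}'=\iota\overline L$ and have linearly independent entries in $\fm_S/(\fm_S^2,\fm_\Lambda)$;
\item a surjection $\mR:=\big(S[[b,b']]/(Lb,L'b')\big)_0\twoheadrightarrow R_\infty$, where $R_\infty\otimes_S\Lambda=R$;
\item a triangle $C_c\to C\to(S\partial_1\oplus S\partial_2)[-1]$ with $C\cong R\Hom(C_c,S)[-3]$, such that $M:=H^2(C_c)$ satisfies $M\otimes_S\Lambda=M_\emptyset$;
\item a linear form $e:M\to S^+$ for which $e(\partial_1)$ is a unit.
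\end{itemize}
Let $J\subset\mR$ be generated by the $b_ib'_j$, so that $\mR=S\oplus J$. We write $\overline a$ for the image of $a\in\mR$ in $\mR/J=S$.

\begin{prop}\label{patch}
The $S$-module $M$ has rank one and projective dimension at most one. It is an $R_\infty$-module, $t(\Frob_v)$ acts on it as $T_v$, and $J\partial_1=0$. There is an $\mR$-linear surjection $\pi:M\to\Ext^1_S(M,S)$.
\end{prop}

\begin{proof}
The complex $C_c$ has two terms, in degrees $1$ and $2$. At a weight with $a\neq b$, and after inverting $p$, its differential is injective with one-dimensional cokernel, by Proposition \ref{facts}(4). So $C_c$ is a free resolution of $M$, and $M$ has rank one.

Next we show that $S\partial_1\subset M$ is free. Complete $M$ at the prime of $S$ given by weight two, and take the direct summand on which the $T_v$ have Eisenstein eigenvalues. By Proposition \ref{facts}(4) its fibre is one-dimensional and its $\Tor_1$ with the residue field vanishes. So it is free of rank one. It is generated by $\partial_1$ because $e(\partial_1)$ is a unit. Hence $S\partial_1\cong S$, and $M/S\partial_1$ is torsion.

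Consider the ring of sequences $(h_N)$, where $h_N$ is a polynomial over $S$ in the Hecke operators of level $Q_N$. It acts on the patched triangle, and it surjects onto $R_\infty$ through $T_v\mapsto t(\Frob_v)$ and $\theta_v^{\rm aut}\mapsto\theta_v$. An element of the kernel kills $M/S\partial_1$ by Theorem \ref{LGC}, and it kills $\partial_1$ by Proposition \ref{facts}(3). It therefore acts through a map from a torsion module to a free module, which is zero. So $R_\infty$ acts on $M$, and it acts on $\partial_1$ through the Eisenstein retraction. The map $\pi$ is $H^2(C_c)\to H^2(C)=\Ext^1_S(M,S)$. It is surjective because the boundary complex has no $H^2$.
\end{proof}

\subsection{The ring $\mR$}
If $r=0$ then $\mR=S$. In this subsection and the next we assume $r\geq1$. Put $\ell=\det L$, $\ell'=\det L'$ and $\fd=(\ell,\ell')\subset\mR$. By Cramer's rule $\fd J=0$.

\begin{lemma}\label{ring}
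\begin{enumerate}
\item The ring $\mR$ is reduced. Its minimal primes are $J$ and a prime $\fc$ with $\dim\mR/\fc=d-1$.
\item Reduction modulo $J$ identifies $\fd$ with the ideal of $S$ generated by the regular sequence $\overline\ell,\overline\ell{}'$.
\item If $\mR$ is finite over $S$, then it has projective dimension at most one over $S$, and $\Ext^1_S(\mR,S)$ is a cyclic $\mR$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take the entries of $L$ and $L'$ as part of the coordinates of $S[[b,b']]$. Let $U$ be the polynomial ring over $\Oo$ in these entries and the remaining coordinates of degree zero. Let $\fu\subset U$ be generated by $\varpi$ and the variables. Put $A=U[b,b']/(Lb,L'b')$. Then $\mR$ is the completion of $A_0$, that is, the product of its homogeneous pieces for the grading by total degree.

The scheme $\operatorname{Spec}A$ has four strata, according to whether $b$ and $b'$ vanish. Each is irreducible of dimension $d$, since for $b\neq0$ the equation $Lb=0$ imposes $r$ independent linear conditions on $L$. So $A$ is a complete intersection. It is smooth over $\Oo$ at the generic point of each stratum, hence reduced. Three of the strata map into $V(J)$. The fourth maps with one-dimensional fibres onto the complement of $V(J)$ in $\operatorname{Spec}A_0$. This proves (1) for $A_0$. It follows for $\mR$ because the completion of a graded domain is a domain. The ideal $\fd\cap J$ has square zero, so it vanishes, and (2) follows.

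For (3) we compute local cohomology as one does for invariants of a torus (compare \cite{VdB}). The maximal ideal of $A_0$ cuts out $V(\fu,b)\cup V(\fu,b')$ in $\operatorname{Spec}A$. The Mayer--Vietoris sequence gives
$$H^i_{(\fu,b)}(A)_0\oplus H^i_{(\fu,b')}(A)_0\to H^i_{\fm_\mR}(\mR)\to H^{i+1}_{(\fu,b,b')}(A)_0.$$
The only local cohomology of $U[b,b']$ with support in $(\fu,b')$ is
$$H^{d+r}=H^d_\fu(U)\otimes\Oo[b]\otimes(b_1'\cdots b'_r)^{-1}\Oo[b_1'^{-1},\dots,b_r'^{-1}],$$
which lives in degrees at least $r$. Tensor it with the Koszul complex on $Lb$ and $L'b'$. The only term that meets degree zero is the top exterior power on the $r$ relations of degree $-1$. So $H^i_{(\fu,b')}(A)_0=0$ for $i\neq d$, and the same holds for $(\fu,b)$.

Since $A$ is Cohen--Macaulay of dimension $d$, we get $H^i_{\fm_\mR}(\mR)=0$ for $i<d-1$. We also get that $H^{d-1}_{\fm_\mR}(\mR)$ embeds into $H^d_{(\fu,b,b')}(A)_0$. The degrees of the variables add up to zero, and so do those of the relations. So the canonical module of $A$ is free on a generator of degree zero, and the last module is the Matlis dual of $\mR$. Now (3) follows from the Auslander--Buchsbaum formula and local duality over $S$.
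\end{proof}

\subsection{Embedding the Eisenstein ideal}

\begin{thm}\label{key}
There is an element $w\in M$ such that $J\to M$, $x\mapsto xw$, is injective, and $M/Jw$ is supported on $V(J)$ and has projective dimension at most one over $S$.
\end{thm}

\begin{proof}
The elements $\overline\ell$ and $\overline\ell{}'=\iota\overline\ell$ have the same image $s$ in $S^+$. The entries of $\overline L+\overline L{}'$ are fixed by $\iota$, and those of $Z=\overline L{}'-\overline L$ are negated by it. By their linear independence, the entries of $\overline L$ are part of a system of coordinates of $S^+$, and those of $Z$ are part of a basis of the free $S^+$-module $\ft/\ft^2$. In particular $s$ is a generic determinant, and $D=S^+/(s)$ is a domain. Let $\xi$ be the kernel of $\mR\to S\to D$.

\emph{Step 1: the choice of $w$.} Put $e_0(m)=e(\ell m)$. Since $J\ell=0$, we have $e_0(am)=\overline a\,e_0(m)$ for $a\in\mR$. So $e_0$ specializes in weight two to a form $f$ as in Theorem \ref{denom}, and $f(\partial_1)$ is a unit times $\ell_2$. If $f$ were divisible by $\varpi$, then $f/\varpi$ would contradict that theorem. Hence $e_0$ is surjective. Choose $w$ with $e_0(w)=1$, and let $\overline e:M\to D$ be the reduction of $e_0$.

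We have $\overline\ell\,\ell'=\ell\ell'=\overline\ell{}'\ell$ in $\mR$. This gives $s\,e(\ell'm)=s\,e(\ell m)$, and so
\begin{equation}\label{both}
e(\ell'm)=e(\ell m)\qquad(m\in M).
\end{equation}
It follows that $e_0-se$ kills $\fd M$. Its reduction modulo $s$ is $\overline e$. Hence $\overline e$ factors through the quotient $M'$ of $M/(\fd,\ft)M$ by its $S^+$-torsion. In particular $M'_\xi\neq0$.

\emph{Step 2: multiplicity one at $\xi$.} Put $V=\mR_\xi/(\fd,\ft)$. Its maximal ideal is generated by $J$. The module $J/J^2$ is the tensor product of the two $S$-modules presented by $\overline L$ and $\overline L{}'$. Both matrices have corank one at $\xi$, so $J_\xi$ is principal. Thus $V$ is either Artinian or a discrete valuation ring. The non-unit $s$ acts injectively on $M'_\xi\neq0$. So $V$ is a discrete valuation ring and $M'_\xi$ is free over it.

Let $\fq\subset\xi$ be the prime of $\mR$ corresponding to the zero ideal of $V$. It does not contain $J$. It is associated to $M'$, so $\mR/\fq$ is a finite extension of $S^+$. Hence $\fq$ is contained in a prime of $\mR$ lying over the weight two point of $S^+$. By Proposition \ref{facts}(4) and Nakayama's lemma $M$ is cyclic at that prime, and therefore at $\fq$. We conclude that $M'_\xi\cong V$.

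All associated primes of $M$ have dimension at least $d-1$, by Proposition \ref{patch}. One of them is contained in $\fq$, and by Lemma \ref{ring}(1) it must be $\fc$. So $\mR/\fc$ embeds into $M$, and $\mR$ is finite over $S$. Moreover $M_\fc$ is one-dimensional over the field $\mR_\fc$.

\emph{Step 3: a principal ideal.} Put $W=\Ext^1_S(\mR,S)=\Ext^1_S(J,S)$. This module is cyclic by Lemma \ref{ring}(3), is killed by $\fd$, and is non-zero at $\fc$. Hence $(W/\ft W)_\xi\cong V$. Pull back along $\fd\subset\mR\to M$, $a\mapsto aw$. By Lemma \ref{ring}(2) we get an $\mR$-linear map
$$\beta:\Ext^1_S(M,S)\to W\to\Ext^1_S(\fd,S)\otimes_SS^+=D.$$
The composite of $\pi$ with the map to $(W/\ft W)_\xi$ factors through $M'_\xi$, because $V$ has no $S^+$-torsion. So $\beta\pi$ and $\overline e$ both factor through $M'_\xi/\xi M'_\xi$, which is a line over the fraction field of $D$. As $\overline e(w)=1$, we obtain $\beta\pi=\beta(\pi w)\,\overline e$. Since $\pi$ is surjective, the image of $\beta$ is a principal ideal of $D$.

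\emph{Step 4: this ideal is $D$.} Let $\tau:\ft/\ft^2\to S^+$ be linear. Pushing out $0\to\ft/\ft^2\to S/\ft^2\to S^+\to0$ along $\tau$ gives a connecting map
$$\delta_\tau:\Hom_S(M,S^+)\to\Ext^1_S(M,S^+)=\Ext^1_S(M,S)\otimes_SS^+.$$
The equality holds because $M$ has projective dimension at most one. By \eqref{both}, the pullback of $e$ to $\fd$ sends both $\ell$ and $\ell'$ to $1$. The only relation between these two generators is $\overline\ell{}'\cdot\ell-\overline\ell\cdot\ell'=0$. By naturality of the connecting map, $\beta(\delta_\tau e)$ is therefore, up to sign, the class of
$$\tau(\overline\ell{}'-\overline\ell)=\tr\big(\operatorname{adj}(\overline L)\,\tau(Z)\big).$$
The matrix $\tau(Z)$ is arbitrary. So the image of $\beta$ contains all minors of $\overline L$ of size $r-1$. These generate the unit ideal of $D$ if $r=1$, and an ideal of height three if $r\geq2$. By Krull's principal ideal theorem and Step 3, $\beta$ is surjective.

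\emph{Step 5: conclusion.} Since $W$ is cyclic, the surjectivity of $\beta$ implies that $\Ext^1_S(M,S)\to W=\Ext^1_S(J,S)$ is surjective. In particular $J\to M$ is non-zero at $\fc$, and so it is an isomorphism there by Step 2. As $\fc$ is the only associated prime of $J$, the map is injective. Both $J$ and $M$ have projective dimension at most one, so the long exact sequence gives $\Ext^i_S(M/Jw,S)=0$ for $i\geq2$. Thus $M/Jw$ has projective dimension at most one. Its associated primes have dimension at least $d-1$ and differ from $\fc$, so they contain $J$.
\end{proof}

\subsection{Modularity theorem}
We now restate Theorem \ref{intro} with all its hypotheses and complete its proof.

\begin{thm}\label{main}
Let $F$ and $p$ satisfy \eqref{standing}. Let $\phi$ be an unramified Hecke character of infinity type $z^2$ with $\phi(\varpi_{\fpb})\not\equiv1\pmod\varpi$. Then $t(\Frob_v)\mapsto T_v$ defines isomorphisms
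$$R\cong\bT\qquad\text{and}\qquad R_\kappa\cong\bT_\kappa$$
for every arithmetic weight $\kappa$. The kernel $J_\kappa$ of the Eisenstein homomorphism $\bT_\kappa\to\Oo$ satisfies
$$J_\kappa/J_\kappa^2\cong(B_\emptyset\otimes_\Lambda B'_\emptyset)\otimes_{\Lambda,\kappa}\Oo.$$
In weight two this module is $X\otimes_\Oo X$.
\end{thm}

\begin{proof}
Let $A$ be $\Lambda$, or $\Oo$ regarded as an $S$-algebra through $\kappa$. By Proposition \ref{patch} and the Chebotarev density theorem, we have surjections from $\mR\otimes_SA$ to $R\otimes_\Lambda A$, and from there to the Hecke algebra of $M\otimes_SA$. So it suffices to show that $\mR\otimes_SA=A\oplus(J\otimes_SA)$ acts faithfully on $M\otimes_SA$.

An element that acts as zero kills the Eisenstein lines of Proposition \ref{facts}(4). Arithmetic weights are dense in $\operatorname{Spec}\Lambda$, so in both cases it lies in $J\otimes_SA$. If $r=0$ we are done. Otherwise take $w$ as in Theorem \ref{key}. The module $M/Jw$ has rank one, so it has a resolution
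$$0\to S^k\to S^{k+1}\to M/Jw\to0.$$
Tensor it with $E$ through any arithmetic weight $\kappa$. The cokernel becomes a quotient of $M_\kappa\otimes E$ supported at the Eisenstein eigenvalues, so it has dimension at most one. Hence $E^k\to E^{k+1}$ is injective, and so is $A^k\to A^{k+1}$. This says that $\Tor_1^S(M/Jw,A)=0$. Therefore $x\mapsto xw$ is injective on $J\otimes_SA$, and the action is faithful.

We have also shown that $\bT_\kappa=\mR\otimes_{S,\kappa}\Oo$. The formula for $J_\kappa/J_\kappa^2$ follows, since $J/J^2$ is the tensor product of the modules presented by $\overline L$ and $\overline L{}'$.
\end{proof}

\begin{cor}\label{modular}
Keep the hypotheses of Theorem \ref{main}.
\begin{enumerate}
\item The ring $R$ is finite over $\Lambda$, and each $R_\kappa[1/p]$ is a product of fields.
\item Let $\rho:G_\emptyset\to\GL_2(A)$ be a deformation of any extension of $\chi$ by $1$, with determinant $\Psi$. Suppose that it has an unramified rank one subrepresentation at $\fp$, which is a direct summand as an $A$-module, and an unramified rank one quotient at $\fpb$. Then there is a homomorphism $\bT_2\to A$ sending $T_v$ to $\tr\rho(\Frob_v)$.
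\item Let $\rho:G_\emptyset\to\GL_2(\overline\bQ_p)$ be continuous and irreducible, and suppose that its trace is an ordinary pseudodeformation of arithmetic weight of type $(a,b)$. Then $a=b$, and $\rho\cong\rho_\pi$ for an ordinary cuspidal automorphic representation $\pi$ of $\GL_2(\mathbf A_F)$.
\end{enumerate}
\end{cor}

\begin{proof}
Combine Theorem \ref{main} with Proposition \ref{facts}(4). In (2), the trace of $\rho$ is an ordinary pseudodeformation of weight two.
\end{proof}

\begin{rem}\label{compare}
Under the hypotheses of \cite[Theorem 5.17]{BK09}, the space of extensions of $\chi$ by $1$ unramified outside their set $\Sigma$ is one-dimensional \cite[Theorem 3.2]{BK09}. By the Euler characteristic formula the corresponding global $H^2$ vanishes. Poitou--Tate duality then gives $H^2(D_\fp,\chi^{-1})=0$, which is \eqref{NA}. Moreover the traces of their $\Sigma$-minimal deformations are unramified outside $p$: by definition at primes with $Nv\equiv1\pmod p$, and by Lemma \ref{tame} at the others. So their modularity theorem is a case of Corollary \ref{modular}(3), after twisting by $\phi_2$.
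\end{rem}

\begin{example}\label{ex}
Take $F=\bQ(\sqrt{-51})$ and $p=5$. In \cite[Example 5.20]{BK09} modularity is obtained for one of the two characters $\phi$. That argument assumes that the valuation of $L^{\rm int}(0,\phi)$ is exactly one, and it uses a class number computed under GRH. Our hypotheses can be checked by hand. The class number of $F$ is $2$, and $3,17\not\equiv\pm1\pmod5$. The ideal $\fpb^2$ is generated by an element $y=(7\pm\sqrt{-51})/2$, and $y\equiv\tr y\equiv2\pmod\fp$. Hence $\phi(\varpi_{\fpb})=\pm y^{-1}\equiv\pm3\pmod\varpi$. So Theorem \ref{main} applies unconditionally to both characters.
\end{example}

\end{document}
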